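\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\setlist[enumerate]{label=(\roman*), itemsep=4pt, topsep=4pt}
\setlist[itemize]{itemsep=4pt, topsep=4pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Tconj}{Tate conjecture}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trd}{Trd}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Spin{\mathrm{Spin}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\HH{\mathfrak{H}}
\def\cA{\mathcal{A}}
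\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cEnd{\mathcal{E}\mathit{nd}}

\title{The Tate conjecture and special divisors on compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Tate conjecture, in all codimensions, for every good reduction of a compact quotient of the Siegel upper half space of genus $2$.
This completes the Tate conjecture for divisors on good reductions of compact Shimura varieties attached to simple groups which are not of type $A$.
The main step is a Lefschetz principle over finite fields: in dimension at least $3$, the Tate conjecture for divisors passes from the components of one big divisor, however singular, to the ambient variety.
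\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The Tate conjecture \cite{t2} describes the classes of algebraic cycles in terms of the Galois action on \'etale cohomology.
Over a finite field it is open even for divisors, since no substitute for the Lefschetz $(1,1)$ theorem is available there.

\subsection{Tate conjecture}

Let $Y$ be a smooth projective variety over a finite field $k$ of characteristic $p$, and let $\ell \ne p$ be a prime.

\begin{Tconj}
For each $i$, the space $H^{2i}(Y_{\bar k}, \QQ_\ell(i))^{\Gal(\bar k/k)}$ is spanned by the classes of algebraic cycles of codimension $i$ on $Y$.
\end{Tconj}

We refer to the case $i=1$ as (T).
It does not depend on $\ell$, and it is equivalent to the finiteness of the Brauer group of $Y$.
Tate \cite{t1} proved (T) for abelian varieties and for products of curves.
It is also known for K3 surfaces (see \cite{mau}, \cite{ch}, \cite{mp} for odd $p$) and for certain other families with $h^{2,0}=1$ \cite{hyz}.
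For abelian varieties, the conjecture now holds for all $i$, by the recent proof \cite{oai} of the Hodge conjecture for CM abelian varieties and earlier work of Milne (see \cite{mi2}).

\subsection{Shimura varieties}

Let $\Omega$ be a bounded symmetric domain and $\Gamma$ a torsion-free cocompact lattice in $\Aut(\Omega)^0$.
Then $X = \Gamma \backslash \Omega$ is a smooth projective variety over $\CC$.
The connected components of a compact Shimura variety of neat level are of this form.
By a \emph{good reduction} of $X$, we mean the special fiber $X_0$ of a smooth projective scheme $\cX$ over the ring of integers of a finite extension $K$ of $\QQ_p$ such that $\cX_{\CC} \cong X$ for some isomorphism $\bar K \cong \CC$.

If $h^{2,0}(X)=0$, then $H^2$ is spanned by divisor classes already in characteristic $0$, and (T) for $X_0$ is immediate.
For irreducible lattices in groups which are not of type $A$, this remark covers every domain but one, the Siegel upper half space $\HH_2$ of genus $2$ (see \S \ref{s:higher}).
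On compact quotients of $\HH_2$, theta series give nonzero holomorphic $2$-forms \cite{an}, \cite{li}, and there is no reason for a Tate class on $X_0$ to come from characteristic $0$.

Over number fields, the Tate classes on the noncompact Siegel threefolds were studied by Weissauer \cite{we}, He--Hoffman \cite{hh}, and Qiu \cite{qi}.
Over finite fields, Xiao--Zhu \cite{xz} used basic loci to construct cycles in the middle degree of many Shimura varieties, which account for the Tate classes under a genericity hypothesis.
These results say nothing about $H^2(X_0)$ for the threefolds above.
The theorems on abelian varieties do not apply directly either, since $X$ has trivial Albanese variety.

\subsection{Purpose of this paper}

Our aim is to prove the Tate conjecture for every good reduction of a compact quotient $X$ of $\HH_2$.

The starting point is the subgroup $\mathrm{SL}_2 \times \mathrm{SL}_2$ of $\Sp_4$.
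It gives many maps from products of curves to $X$, and a Tate class becomes algebraic when it is pulled back to the reduction of such a product.
But pushing forward the resulting cycle produces a curve on $X_0$, whereas we need a divisor.
To get the divisor, we use the following two statements:

\begin{itemize}
\item[(P)]
A compact quotient of $\HH_2$ carries an effective big divisor, each component of which is the image of a product of two curves.

\item[(L)]
Let $Y$ be a smooth projective variety of dimension at least $3$ over a finite field, and $D$ an effective big divisor on $Y$.
Suppose that each component of $D$ receives a generically finite dominant rational map from a smooth projective variety satisfying (T).
Then $Y$ satisfies (T).
\end{itemize}

An average over Hecke translates gives:

\begin{prop}\label{p:P}
The statement $(\mathrm{P})$ holds.
\end{prop}

The surfaces in (P) may degenerate badly in characteristic $p$, but this turns out to be harmless:

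\begin{prop}\label{p:LP}
If $(\mathrm{L})$ holds, then every good reduction of a compact quotient of $\HH_2$ satisfies $(\mathrm{T})$.
\end{prop}

Most of the paper is devoted to (L), and we obtain:

\begin{thm}\label{t:main}
\hfill
\begin{enumerate}
\item The statement $(\mathrm{L})$ holds.
\item Let $X_0$ be a good reduction of a compact quotient of $\HH_2$.
Then the Tate conjecture holds for $X_0$ in every codimension, and $\Br(X_0)$ is finite.
Moreover, for each $i$, the order of the pole of $\zeta(X_0,s)$ at $s=i$ is the rank of the group of cycles of codimension $i$ modulo numerical equivalence.
\end{enumerate}
\end{thm}

Several remarks are in order.

\begin{itemize}
\item
There is no condition on $p$, which may be $2$.
The lattice need not be a congruence subgroup, and the model $\cX$ need not be a canonical one.

\item
The results closest to (L) are due to de Jong and Morrow, who showed that (T) for \emph{all} surfaces implies (T) in every dimension (see \cite[\S 4]{mo}).
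For a single smooth ample divisor $D \subset Y$, Morrow \cite[\S 1]{mo} proved that a crystalline class on $Y$ is algebraic if its restriction to $D$ comes from $\Pic(D) \otimes \QQ$.
Lazda--P\'al \cite{lp} extended the underlying variational theorem to semistable families.

\item
The statement (L) goes further in two ways.
First, $D$ is only assumed to be big, and its singularities are arbitrary.
Second, (T) for the components of $D$ yields only a combination of line bundles with \emph{$p$-adic} coefficients.
This is a real difficulty: over $k[[t]]$, the variational theorem is false with $p$-adic coefficients \cite{lp}.
\end{itemize}

Combining Theorem \ref{t:main} with known vanishing theorems, we get:

\begin{cor}\label{c:all}
Let $X = \Gamma \backslash \Omega$ be compact, with $\Gamma$ irreducible.
If $\Aut(\Omega)^0$ has no simple factor of type $A$, then every good reduction of $X$ satisfies $(\mathrm{T})$.
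\end{cor}

We do not settle type $A$, which includes Shimura surfaces and ball quotients.
In that type we treat only the fourfolds attached to quadratic forms of signature $(4,2)$, at all but finitely many primes (Theorem \ref{t:four}).

\subsection{Lefschetz principle}

The statement (T) for $Y$ says that every element $\beta$ of the $p$-adic Tate module of $\Br(Y)$ is zero.
Suppose for simplicity that $\dim Y = 3$ and that $D$ is very ample, and let $D_n$ be the divisor $nD$, viewed as a subscheme.
There are three steps in the proof of (L).

\begin{itemize}
\item
We know that $\beta$ vanishes at the generic points of $D$.
Since Picard groups over finite fields are finitely generated, we can deduce that $\beta$ vanishes on the scheme $D$, and then on each $D_n$.

\item
Thus an Azumaya algebra $\cA$ representing a term of $\beta$ becomes isomorphic to $\cEnd(\cV)$ on $D_n$.
As $n$ varies, $\cV|_D$ changes by line bundles, whose size we can a priori bound only by $O(n)$.
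Using the infinite divisibility of the Brauer class and Dirichlet's approximation theorem, we improve this to $o(n)$ along a sequence of $n$, after multiplying the class by an integer prime to $p$.

\item
This small gain suffices.
A dimension count produces sections $s$ of $\cV(m)$ and $s'$ of $\cV^\vee(m)$, with $m$ about $n/5$, such that $s \otimes s'$ extends to a nonzero section of $\cA(2m)$ on $Y$.
The quadratic equations which say that this section has rank one hold on $D_n$, and hence on $Y$.
So $\cA$ is split.
\end{itemize}

The passage through infinitesimal neighborhoods goes back to Grothendieck \cite{sga2}, and the use of Frobenius to extend line bundles to them is familiar from Lefschetz theorems such as that of Bhatt--de Jong \cite{bdj}.
The last step is in the spirit of the algebraization arguments surveyed by Bost \cite{bo}.
Ample combinations of special divisors were used, for a different purpose, in the work of Maulik \cite{mau} and Charles \cite{ch} on K3 surfaces.

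\subsection*{Notation}

Throughout, $k$ is a finite field of characteristic $p$.
A variety over $k$ is an integral separated scheme of finite type; it need not be geometrically integral.
For a scheme $Y$, we put $\Br(Y) = H^2_{\text{\'et}}(Y, \Gm)$, and we write $\kappa(y)$ for the residue field of a point $y$.
The group $\Pic(Y)$ is written additively.
We put $h^i = \dim H^i$.

\section{\textbf{Brauer groups}}\label{s:brauer}

This section collects the facts on Brauer groups which will be needed, and restates (T) in terms of them.

\subsection{Tate modules}

For an abelian group $M$, let $T_pM = \varprojlim M[p^e]$, where the transition maps are multiplication by $p$.
The functor $T_p$ is left exact, and $T_pM=0$ if $M$ is finitely generated or has finite exponent.
For a scheme (or a ring) $Y$, put
\[
 T(Y) = T_p \Br(Y).
\]
We write its elements as $\beta = (\beta_e)_{e \ge 1}$.
The following is due to Tate and Milne; see \cite[\S 4]{t2} and \cite[Theorem 0.4]{mi1}, and also \cite[Proposition 4.1]{mo}.

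\begin{prop}\label{p:equiv}
For a smooth projective variety $Y$ over $k$, the following are equivalent: $(\mathrm{T})$ holds for one $\ell \ne p$; $(\mathrm{T})$ holds for all $\ell \ne p$; $\Br(Y)$ is finite; $T(Y)=0$.
\end{prop}

We also use the following standard results.

\begin{itemize}
\item
If $Y$ is a regular integral noetherian scheme, then $\Br(Y)$ injects into the Brauer group of the function field \cite[\S 3.5]{cts}.
Moreover $\Br(Y) = \Br(U)$ for an open subscheme $U$ whose complement has codimension at least $2$ \cite{ce}.

\item
If $Y$ is a projective scheme over $k$, then every torsion class in $\Br(Y)$ is represented by an Azumaya algebra.
This is Gabber's theorem \cite[\S 4.2]{cts}.

\item
If $Y$ is a projective scheme over $k$, then $\Pic(Y_{\bar k})^{\Gal(\bar k/k)}$ and its subgroup $\Pic(Y)$ are finitely generated.
Indeed, the N\'eron--Severi group is finitely generated \cite[XIII, Th\'eor\`eme 5.1]{sga6}, and the identity component of the Picard scheme has finitely many $k$-points.
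\end{itemize}

\subsection{Vanishing at a point}

We say that $\beta \in T(Y)$ \emph{vanishes at} $y \in Y$ if its image in $T(\kappa(y))$ is zero.

\begin{lem}\label{l:basic}
\hfill
\begin{enumerate}
\item If $E'/E$ is a finite extension of fields, then $T(E) \to T(E')$ is injective.
\item If $Y$ is of finite type over $k$ and $Y' \subset Y$ is defined by a nilpotent ideal, then $T(Y) \to T(Y')$ is injective.
\item If $Y$ is of finite type over $k$ and $\beta \in T(Y)$ vanishes at $y$, then $\beta$ vanishes at every point of the closure of $y$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the kernel of $\Br(E) \to \Br(E')$ is killed by $[E':E]$.
In (ii), let $I$ be the ideal.
The kernel of $\Br(Y) \to \Br(Y')$ is a quotient of $H^2_{\text{\'et}}(Y, 1+I)$, and the sheaf $1+I$ is killed by a power of $p$.

For (iii), it is enough to consider a point $y'$ of codimension $1$ in the closure of $y$.
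Let $R$ be the local ring of the normalization of this closure at a point above $y'$.
Then $R$ is a discrete valuation ring with fraction field $\kappa(y)$, so that the image of $\beta$ in $T(R)$ is zero.
The residue field of $R$ is finite over $\kappa(y')$, and we conclude by (i).
\end{proof}

In particular, to prove (T) we are free to replace $k$ by a finite extension.

\subsection{Twisted sheaves}\label{ss:twisted}

Let $Y$ be a projective scheme over $k$ and $N$ a power of $p$.
The Kummer sequence in flat cohomology reads
\begin{equation}\label{e:kummer}
 0 \longrightarrow \Pic(Y)/N \longrightarrow H^2_{\mathrm{fppf}}(Y, \mu_N) \longrightarrow \Br(Y)[N] \longrightarrow 0.
\end{equation}
Let $\alpha$ be an element of the middle group, with image $b$ in $\Br(Y)$, and let $\cG \to Y$ be a $\mu_N$-gerbe with class $\alpha$.
A vector bundle on $\cG$ is called \emph{twisted} if $\mu_N$ acts on it by the tautological character.
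Those on which $\mu_N$ acts trivially are identified with vector bundles on $Y$.
We need two facts (see \cite[\S 3.1]{lie}).

\begin{itemize}
\item
By Gabber's theorem, there is a twisted vector bundle $\cE$ of positive rank.
Then $\cEnd(\cE)$ is an Azumaya algebra on $Y$ with class $b$, up to a sign which depends on conventions.

\item
If $\alpha$ is the image of $M \in \Pic(Y)$, then $\cG$ is the gerbe of $N$-th roots of $M$.
Thus there is a twisted line bundle $\cN$ with $\cN^{\otimes N} \cong M$.
In this case $\cE \otimes \cN^{-1}$ is a vector bundle on $Y$, whose endomorphism algebra is $\cEnd(\cE)$.
\end{itemize}

\section{\textbf{Special divisors}}\label{s:special}

Here we work over $\CC$ and prove (P).

\subsection{Orthogonal groups}\label{ss:orth}

Let $F$ be a totally real number field with a fixed real place $\tau$, and let $n \ge 2$.
Let $V$ be an anisotropic quadratic space over $F$ which has signature $(n,2)$ at $\tau$ and is positive definite at the other real places.
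Let $\Omega_V$ be the space of negative definite planes in $V_\tau = V \otimes_{F,\tau} \RR$.
With its usual complex structure, it is a bounded symmetric domain of dimension $n$, which is irreducible if $n \ge 3$.
Put
\[
 G = \SO(V)(F) \cap \SO(V_\tau)^0.
\]
By real approximation, $G$ is dense in $\SO(V_\tau)^0$.
If $\Gamma \subset G$ is a torsion-free arithmetic subgroup, we call $X = \Gamma \backslash \Omega_V$ a \emph{compact orthogonal Shimura variety}.

Assume that $n \ge 3$, and let $x \in V$ be a vector such that $(x,x)$ is totally positive.
Then $x^\perp$ is a space of the same kind, with $n$ replaced by $n-1$.
The inclusion $\Omega_{x^\perp} \subset \Omega_V$ induces a finite morphism to $X$ from a compact orthogonal Shimura variety attached to $x^\perp$.
Its image is a prime divisor $Z(x)$.

\subsection{Hecke translates}

The next lemma is a form of the averaging argument of Venkataramana \cite{ve}.

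\begin{lem}\label{l:ample}
For $n \ge 3$ and $x$ as above, there is an effective ample divisor on $X$ whose components are all of the form $Z(gx)$ with $g \in G$.
\end{lem}

\begin{proof}
Let $H$ be the space of real harmonic $2$-forms on $\Omega_V$ which are invariant under some subgroup of finite index in $\Gamma$.
We equip it with the $L^2$ inner product, normalized by the volume of the quotient.
The group $G$ acts on $H$ by isometries.
The subspace $H^\Gamma = H^2(X,\RR)$ is finite dimensional, and the orthogonal projection $\pi : H \to H^\Gamma$ sends a form to the average of its finite $\Gamma$-orbit.

Let $c \in H^\Gamma$ be the class of $Z(x)$ and $\omega$ the invariant K\"ahler form.
In the completion of $H$, the closed convex hull of $Gc$ has a unique element $c_0$ of minimal norm, which must be fixed by $G$.
As it is fixed by $\Gamma$, we have $\langle c_0, v \rangle = \langle c_0, \pi v \rangle$ for all $v \in H$, so that $c_0 \in H^\Gamma$.
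By density, the form $c_0$ is invariant under $\SO(V_\tau)^0$, and hence is a multiple of $\omega$.
The multiple is positive, because $\langle gc, \omega \rangle = \langle c, \omega \rangle > 0$ for all $g \in G$.

Now choose a finite convex combination $c' = \sum a_i g_i c$ with rational coefficients which is close to $c_0$.
Then $\pi c'$ is a $(1,1)$-form close to $c_0$ in $H^\Gamma$, so it is positive.
It is the class of an effective $\QQ$-divisor with components of the form $Z(gx)$.
This divisor is ample by Kodaira's theorem.
\end{proof}

\subsection{Proof of (P)}

\begin{lem}\label{l:split}
If $n=3$, then $X$ has an effective ample divisor, each component of which is the image of a product of two curves under a finite morphism.
\end{lem}

\begin{proof}
The determinant $\det V \in F^\times/F^{\times 2}$ is totally positive.
As $\dim V = 5$, the Hasse--Minkowski theorem gives $x \in V$ with $(x,x) = \det V$ modulo squares.
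Then $x^\perp$ is a quaternary space of square determinant, so it is similar to the norm form of a quaternion division algebra $B$ over $F$.
This algebra is split at $\tau$ and ramified at the other real places.
Writing $B^1$ for the group of elements of reduced norm $1$, we have
\[
 \Spin(x^\perp) \cong B^1 \times B^1 \quad \text{and} \quad \Omega_{x^\perp} \cong \HH_1 \times \HH_1,
\]
compatibly with the actions.
If $\Gamma_1 \subset B^1$ is a sufficiently small arithmetic subgroup, then $\Gamma_1 \times \Gamma_1$ maps into $\Gamma$.
Hence $Z(x)$ is the image of $C \times C$, where $C = \Gamma_1 \backslash \HH_1$ is a smooth projective curve.
The same applies to $gx$ for all $g \in G$, and we conclude by Lemma \ref{l:ample}.
\end{proof}

Now let $X$ be any compact quotient of $\HH_2$.
We have $\Aut(\HH_2)^0 = \SO(3,2)^0$, and the adjoint groups of type $B_2$ over a number field are the groups $\SO(V)$ with $\dim V = 5$.
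By the arithmeticity theorem of Margulis \cite{mar}, there is a finite \'etale covering $f : X' \to X$ such that $X'$ is a compact orthogonal Shimura variety.
Let $D'$ be the divisor on $X'$ given by Lemma \ref{l:split}.
Since $f^* f_* D' \ge D'$, the divisor $f_*D'$ is big.
This proves Proposition \ref{p:P}.

\section{\textbf{(L) $+$ (P) $\Longrightarrow$ (T)}}

We now prove Proposition \ref{p:LP}.
Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\cO_K$ and residue field $k$.

\subsection{Degenerations of products of curves}

We say that a surface over $k$ is \emph{dominated by a product of curves} if it receives a dominant rational map from a product of two smooth projective geometrically connected curves over some finite extension of $k$.

\begin{lem}\label{l:degen}
Let $C$ and $C'$ be smooth projective geometrically connected curves over $K$ with semistable reduction.
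Let $\cS$ be an integral flat projective $\cO_K$-scheme of relative dimension $2$ with a dominant morphism $C \times C' \to \cS_K$.
Then each irreducible component $\Sigma$ of $\cS_k$ is dominated by a product of curves.
\end{lem}

\begin{proof}
Let $\cC$ and $\cC'$ be regular semistable models of the two curves.
The scheme $\cC \times_{\cO_K} \cC'$ is regular except at the pairs of nodes.
There it is given \'etale locally by $xy = x'y' = \varpi$, where $\varpi$ is a uniformizer.
Blowing up these points gives a regular scheme $\cP$, and the exceptional divisors are smooth quadrics.
Thus every component of $\cP_k$ is dominated by a product of curves.

Let $\cY$ be the normalization of the closure in $\cP \times_{\cO_K} \cS$ of the graph of $C \times C' \to \cS_K$.
Since $\cY \to \cS$ is surjective, some component $\Sigma'$ of $\cY_k$ maps onto $\Sigma$.
If $\Sigma'$ is not contracted by the birational morphism $\cY \to \cP$, then it is birational to a component of $\cP_k$.
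Otherwise we apply Abhyankar's theorem (\cite{ab}, \cite[VI, Theorem 1.2]{ko}), which says that the exceptional divisors of a proper birational morphism from a normal scheme to an excellent regular scheme are ruled.
So in this case $\Sigma'$ is birational to the product of a curve and $\PP^1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:LP}}

Let $\cX$ be a smooth projective $\cO_K$-scheme whose geometric generic fiber is a compact quotient of $\HH_2$, and let $X_0$ be its special fiber.
Let $D = \sum a_i S_i$ be a divisor as in (P).
After enlarging $K$, we may assume that the $S_i$, the curves, and the maps from their products onto the $S_i$ are defined over $K$, and that the curves have semistable reduction.

Let $\cS_i$ be the closure of $S_i$ in $\cX$.
As $\cX$ is regular, $\sum a_i \cS_i$ is a relative effective Cartier divisor.
Its special fiber $D_0$ satisfies
\[
 h^0(X_0, mD_0) \ge h^0(\cX_K, mD)
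\]
for all $m$ by semicontinuity, and hence is big.
By Lemma \ref{l:degen}, each component of $D_0$ is dominated by a product of curves.
Such products satisfy (T) by \cite{t1}.
Thus (L) gives (T) for $X_0$.

\subsection{Other codimensions}

Let us also explain how Theorem \ref{t:main}(ii) follows from (T) for $X_0$.
The finiteness of $\Br(X_0)$ is part of Proposition \ref{p:equiv}.
By the hard Lefschetz theorem, multiplication by an ample class maps the Tate classes in degree $2$ onto those in degree $4$, which gives the conjecture in codimension $2$.
Codimensions $0$ and $3$ are trivial.
Finally, numerical and homological equivalence agree for divisors with rational coefficients, so that \cite[Theorem 2.9]{t2} gives the orders of the poles at $s=1$ and $s=2$.

\section{\textbf{Proof of (L)}}

It remains to prove (L).
We shall prove the following statement for $d \ge 3$ by induction:

\begin{itemize}
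\item[(L)$_d$]
Let $Z$ be a projective variety of dimension $d$ over a finite field, and $D$ an effective big Cartier divisor on $Z$.
If $\beta \in T(Z)$ vanishes at the generic points of $D$, then it vanishes at the generic point of $Z$.
\end{itemize}

This implies (L).
Indeed, let $Y$ and $D$ be as in (L), and let $\beta \in T(Y)$.
For a component $\Sigma$ of $D$, let $Y' \dashrightarrow \Sigma$ be the given rational map.
It is defined on an open set $U \subset Y'$ whose complement has codimension at least $2$, and $T(U) = T(Y') = 0$.
By Lemma \ref{l:basic}(i), $\beta$ vanishes at the generic point of $\Sigma$.
By (L)$_d$, it then vanishes at the generic point of $Y$.
As $Y$ is regular, $\beta = 0$.

The heart of the matter is the next theorem, to which \S \ref{s:prep} and \S \ref{s:key} are devoted.

\begin{thm}\label{t:key}
Let $Z$ be a normal projective variety of dimension $d \ge 3$ over $k$.
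Let $D$ be an effective Cartier divisor such that $\cO_Z(D)$ is big and globally generated.
If $\beta \in T(Z)$ has zero image in $T(D)$, then $\beta$ vanishes at the generic point of $Z$.
\end{thm}

We admit Theorem \ref{t:key} for the rest of this section.

\subsection{Singular surfaces}

To apply Theorem \ref{t:key}, we have to pass from the generic points of $D$ to the scheme $D$.

\begin{prop}\label{p:glue}
Let $S$ be a projective scheme of dimension at most $2$ over $k$.
If $\beta \in T(S)$ vanishes at the generic points of $S$, then $\beta = 0$.
\end{prop}

\begin{proof}
By Lemma \ref{l:basic}(iii), $\beta$ vanishes at every point of $S$.
The assertion is clear if $S$ is regular, and in particular if $S$ is normal of dimension at most $1$.

Suppose next that $S$ is a normal integral surface, and let $\pi : \tilde S \to S$ be a resolution.
Since $\pi_* \Gm = \Gm$, the Leray spectral sequence gives an exact sequence
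\[
 H^0(S, R^1\pi_*\Gm) \longrightarrow \Br(S) \longrightarrow \Br(\tilde S).
\]
As $\pi^*\beta = 0$, it suffices to show that the first group is finitely generated.
By negative definiteness, there is an effective divisor $E$, whose support is the exceptional locus, such that $\cO_E(-E)$ is ample.
Choose $j \ge 1$ such that $H^1(E, \cO_E(-iE)) = 0$ for all $i \ge j$.
The sheaf $R^1\pi_*\Gm$ is supported on the finite set $\pi(E)$.
Its stalk at a geometric point is the Picard group of the base change of $\tilde S$ to the strict henselization at that point.
Let $L$ be a line bundle on this base change which is trivial on $jE$.
By the choice of $j$, a trivializing section extends successively to $iE$ for all $i \ge j$.
By the theorem on formal functions, $L$ has a global section which does not vanish anywhere on the closed fiber, so $L$ is trivial.
Hence $H^0(S, R^1\pi_*\Gm)$ injects into $\Pic((jE)_{\bar k})^{\Gal(\bar k/k)}$, which is finitely generated.

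For general $S$, we argue by induction on the dimension.
By Lemma \ref{l:basic}(ii), we may assume that $S$ is reduced.
Let $S' \to S$ be the normalization, and let $C \subset S$ and $C' \subset S'$ be the subschemes defined by the conductor.
Omitting direct images under finite morphisms, we have an exact sequence of \'etale sheaves
\[
 1 \longrightarrow \cO_S^\times \longrightarrow \cO_{S'}^\times \times \cO_C^\times \longrightarrow \cO_{C'}^\times \longrightarrow 1,
\]
and hence an exact sequence
\[
 \Pic(C') \longrightarrow \Br(S) \longrightarrow \Br(S') \oplus \Br(C).
\]
We have $\beta|_{S'} = 0$ by the normal case and $\beta|_C = 0$ by induction.
Since $\Pic(C')$ is finitely generated, $\beta = 0$.
\end{proof}

\subsection{The base case}

Let $d=3$.
Choose $m>0$ such that $|mD|$ defines a generically finite rational map, and let $f : Z' \to Z$ be the normalization of the blow-up of its base ideal.
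Then
\[
 f^*(mD) = D' + E,
\]
where $D'$ and $E$ are effective Cartier divisors and $\cO_{Z'}(D')$ is big and globally generated.
By Lemma \ref{l:basic}(iii), $\beta$ vanishes at every point of $D$, so $f^*\beta$ vanishes at every point of $D'$.
Proposition \ref{p:glue} shows that $f^*\beta$ has zero image in $T(D')$.
Now (L)$_3$ follows from Theorem \ref{t:key}.

\subsection{Inductive step}

Let $d \ge 4$.
By Lemma \ref{l:basic}(i) and (iii), we may pull back $D$ and $\beta$ along any generically finite surjective morphism of projective varieties.
By de Jong's theorem on alterations \cite{dj}, we may therefore assume that $Z$ is smooth and geometrically connected, and we may enlarge $k$.

Since $D$ is big, some multiple of it is linearly equivalent to $A+E$ with $A$ ample and $E$ effective.
By Bertini's theorem, after enlarging $k$, there is a smooth connected very ample divisor $Z'$ which is not a component of $D$ or $E$.
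Then $D|_{Z'}$ is effective and big, and $\beta$ vanishes at all of its points.
By (L)$_{d-1}$, $\beta$ vanishes at the generic point of $Z'$.
As $Z'$ is regular, $\beta$ has zero image in $T(Z')$.
Applying Theorem \ref{t:key} to the divisor $Z'$, we obtain (L)$_d$.

\section{\textbf{Preparations for the proof of Theorem \ref{t:key}}}\label{s:prep}

Two estimates are required, one cohomological and one Diophantine.

\subsection{Size of a line bundle}

Let $Y$ be a projective scheme over $k$.
Fix very ample line bundles $H_1, \dots, H_r$ which generate $\Pic(Y)$.
For $L \in \Pic(Y)$, put
\[
 |L| = \min \Bigl\{ \sum_i |a_i| \Bigm| L = \sum_i a_i H_i \Bigr\}.
\]
Up to constant factors and a bounded error, $|L|$ is the norm of $L$ in $\Pic(Y) \otimes \RR$, for any choice of norm.
In particular, there is a constant $C$ such that
\begin{equation}\label{e:root}
 |L| \le C(|NL|+1)
\end{equation}
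for all $L \in \Pic(Y)$ and $N \ge 1$.

\subsection{Growth of cohomology}

Assume that $Y$ has dimension $\delta \ge 2$, and let $\cO(1)$ be a globally generated line bundle on $Y$.
Choosing $\delta+1$ general sections, we get a morphism $f : Y_{\bar k} \to \PP^\delta$ with $f^*\cO(1) = \cO(1)$.
It is finite over a dense open subset of $\PP^\delta$.
For a coherent sheaf $\cF$ on $Y$, put
\[
 c(\cF) = \frac{1}{\delta!} \cdot (\text{generic rank of } f_* \cF_{\bar k}).
\]
Suppose that $\xi$ is the generic point of a component of $Y$ on which the intersection number $\cO(1)^\delta$ is positive.
Then the points above $\xi$ map to the generic point of $\PP^\delta$, and so
\begin{equation}\label{e:strict}
 \cF' \subset \cF \ \text{ and } \ \cF'_\xi \ne \cF_\xi \quad \Longrightarrow \quad c(\cF') < c(\cF).
\end{equation}

\begin{lem}\label{l:growth}
Let $\cF$ be a coherent sheaf on $Y$.
For $L \in \Pic(Y)$ and $j \in \ZZ$, put $R = (1+|L|)(1+|L|+|j|)^{\delta-1}$.
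Then
\[
 h^0(\cF \otimes L(j)) = c(\cF) \max(j,0)^\delta + O(R), \qquad
 h^1(\cF \otimes L(j)) = O(R),
\]
where the implied constants do not depend on $L$ or $j$.
\end{lem}

\begin{proof}
We first claim that if $\cG$ is a coherent sheaf on $Y_{\bar k}$ whose support has dimension at most $e$, then for all $i$ and all $L, L' \in \Pic(Y)$,
\begin{align}
 h^i(\cG \otimes L) & = O\bigl((1+|L|)^e\bigr), \label{e:g1} \\
 h^i(\cG \otimes L \otimes L') - h^i(\cG \otimes L') & = O\bigl(|L| (1+|L|+|L'|)^{e-1}\bigr) \quad \text{if } e \ge 1. \label{e:g2}
\end{align}
The estimate \eqref{e:g1} is clear for $e=0$.
Let $e \ge 1$.
For each $a$, a section of $H_a$ which does not vanish at any associated point of $\cG$ gives an exact sequence
\[
 0 \longrightarrow \cG \longrightarrow \cG \otimes H_a \longrightarrow \cG_a \longrightarrow 0,
\]
in which the support of $\cG_a$ has dimension at most $e-1$.
We can go from $L'$ to $L \otimes L'$ in $|L|$ steps, each of which is a twist by some $H_a^{\pm 1}$.
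Thus \eqref{e:g1} for the $\cG_a$ gives \eqref{e:g2} for $\cG$.
Taking $L'$ trivial, we get \eqref{e:g1} for $\cG$, and the claim follows by induction.

By \eqref{e:g2} with $L' = \cO(j)$, it suffices to prove the lemma when $L$ is trivial.
The sheaves $R^if_*\cF_{\bar k}$ for $i>0$ are torsion, and $f_*\cF_{\bar k}$ contains a subsheaf of the form $\cO(-a)^{\oplus \delta!\, c(\cF)}$ with torsion quotient.
The cohomology of the $j$-th twist of a torsion sheaf on $\PP^\delta$ has dimension $O((1+|j|)^{\delta-1})$.
By the Leray spectral sequence, we are reduced to line bundles on $\PP^\delta$.
For these the assertion holds because $\delta \ge 2$.
\end{proof}

\subsection{Approximation of $p$-adic line bundles}

\begin{lem}\label{l:dirichlet}
Let $\lambda \in \Pic(Y) \otimes \ZZ_p$ and $\eta > 0$.
Then there are arbitrarily large integers $e$ for which one can find an integer $u$ prime to $p$ and $M \in \Pic(Y)$ such that
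\[
 M \equiv u\lambda \pmod{p^e} \quad \text{and} \quad |M| \le \eta\, p^e.
\]
\end{lem}

\begin{proof}
Using the generators $H_i$, we may replace $\Pic(Y)$ by $\ZZ^r$.
Fix an integer $B > r/\eta$, and let $e'$ be any integer with $p^{e'} > B^r$.
By Dirichlet's theorem on simultaneous approximation, there are an integer $w$ with $1 \le w \le B^r$ and $M' \in \ZZ^r$ such that $M' \equiv w\lambda \pmod{p^{e'}}$ and all coordinates of $M'$ have absolute value at most $p^{e'}/B$.
Write $w = p^v u$ with $u$ prime to $p$.
Since $p^v \le B^r < p^{e'}$, the vector $M'$ is divisible by $p^v$.
Then $M = M'/p^v$ and $e = e'-v$ have the required properties.
As $v$ is bounded, $e$ tends to infinity with $e'$.
\end{proof}

\section{\textbf{Proof of Theorem \ref{t:key}}}\label{s:key}

Let $Z$ and $D$ be as in Theorem \ref{t:key}.
Put $\cO(1) = \cO_Z(D)$, let $t$ be the section of $\cO(1)$ defining $D$, and let $D_n$ be the subscheme defined by $t^n$.
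We fix a size function $|\cdot|$ on $\Pic(D)$.

\subsection{A splitting criterion}

The following proposition says that a splitting of an Azumaya algebra on $D_n$ forces a generic splitting, provided that its size is small compared to $n$.

\begin{prop}\label{p:split}
Let $\cA$ be an Azumaya algebra on $Z$ and $\cV_0$ a vector bundle on $D$ whose rank is the degree of $\cA$.
Then there are $\epsilon > 0$ and $n_0$ with the following property.
Suppose that for some $n \ge n_0$, there are a vector bundle $\cV$ on $D_n$ and $L \in \Pic(D)$ such that
\[
 \cA|_{D_n} \cong \cEnd(\cV), \qquad \cV|_D \cong \cV_0 \otimes L, \qquad |L| \le \epsilon n.
\]
Then $\cA$ is split over the function field of $Z$.
\end{prop}

\begin{proof}
We take $\epsilon \le 1$ and put $m = \lfloor n/5 \rfloor$.
All implied constants below are independent of $\epsilon$, $n$, $\cV$, and $L$.

Since $(\cO(1)^{d-1} \cdot D) = (\cO(1)^d) > 0$, there is a component of $D$ on which $\cO(1)^{d-1}$ is positive.
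Let $\xi$ be its generic point.
As $Z$ is normal, $\cO_{Z,\xi}$ is a discrete valuation ring.
We call a section of a vector bundle on $D_n$ \emph{negligible} if its germ at $\xi$ is divisible by $t^{m+1}$.
The negligible sections form a subspace.

\smallskip
\emph{Counting sections.}
Filter $\cV(m)$ by the powers of the ideal of $D$.
The graded pieces are the sheaves
\[
 \cF_j = \cV_0 \otimes L(m-j), \qquad 0 \le j < n,
\]
on $D$.
We apply Lemma \ref{l:growth} to $D$, which has dimension $d-1 \ge 2$.
Put $\sigma = \sum_{i=1}^m i^{d-1}$, so that $\sigma \ge m^d/d$.
The long exact sequences of cohomology give
\begin{equation}\label{e:lower}
 h^0(D_n, \cV(m)) \ge \sum_{j=0}^{n-1} \bigl( h^0(\cF_j) - h^1(\cF_j) \bigr)
 = c(\cV_0)\, \sigma + O\bigl((1+|L|)\, n^{d-1}\bigr).
\end{equation}
On the other hand, let $\cV_1 \subset \cV_0$ be the coherent subsheaf of sections with zero germ at $\xi$.
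If a negligible section lies in the $j$-th step of the filtration and $j \le m$, then its image in $\cF_j$ lies in $\cV_1 \otimes L(m-j)$.
Hence the space of negligible sections of $\cV(m)$ has dimension at most
\begin{equation}\label{e:upper}
 \sum_{j=0}^{m} h^0(\cV_1 \otimes L(m-j)) + \sum_{j=m+1}^{n-1} h^0(\cF_j)
 = c(\cV_1)\, \sigma + O\bigl((1+|L|)\, n^{d-1}\bigr).
\end{equation}
We have $c(\cV_1) < c(\cV_0)$ by \eqref{e:strict}, and the error terms in \eqref{e:lower} and \eqref{e:upper} are $O(n^{d-1} + \epsilon n^d)$.
So there is a constant $\gamma > 0$ such that, if $\epsilon$ is small and $n$ is large, the negligible sections have codimension at least $\gamma n^d$ in $H^0(D_n, \cV(m))$.
The same argument applies to $\cV^\vee(m)$.

\smallskip
\emph{Extension to $Z$.}
Fix a section $s'$ of $\cV^\vee(m)$ which is not negligible.
For a section $s$ of $\cV(m)$, we regard $s \otimes s'$ as a section of $\cA(2m)$ on $D_n$.
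The obstruction to extending it to $Z$ depends linearly on $s$ and lies in $H^1(Z, \cA(2m-n))$.
This space has dimension $O(n^{d-1})$, by Lemma \ref{l:growth} applied to $Z$.
For large $n$, this is less than $\gamma n^d$.
Hence there is a non-negligible $s$ for which the obstruction vanishes, and we obtain
\[
 a \in H^0(Z, \cA(2m)) \quad \text{with} \quad a|_{D_n} = s \otimes s'.
\]
We check that $a \ne 0$.
Let $v$ be the valuation of $\cO_{Z,\xi}$, and choose a basis of the free $\cO_{Z,\xi}/t^n$-module $\cV_\xi$.
Each of $s$ and $s'$ has a coordinate of valuation less than $(m+1)v(t)$.
Since $2m+2 \le n$ for large $n$, the product of these two coordinates is nonzero in $\cO_{Z,\xi}/t^n$.

\smallskip
\emph{Rank one.}
Consider the $\cO_Z$-linear map
\[
 \Phi : \cA \longrightarrow \cA(4m), \qquad x \longmapsto axa - \Trd(ax)\, a,
\]
where $\Trd$ is the reduced trace.
It vanishes on $D_n$, because $a = s \otimes s'$ there.
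Thus $\Phi$ is $t^n$ times a section of $\cEnd_{\cO_Z}(\cA)(4m-n)$.
Now multiplication by $t^j$ identifies the spaces $H^0(Z, \cEnd_{\cO_Z}(\cA)(-j))$ for $j \ge 0$ with a decreasing chain of subspaces of a finite dimensional space.
The intersection of this chain is zero, as one sees at $\xi$, so these spaces vanish for large $j$.
Since $n - 4m \ge n/5$, we conclude that $\Phi = 0$ if $n$ is large.

Let $E$ be the function field of $Z$, and write the generic fiber of $\cA$ as $A = \mathrm{M}_l(\Delta)$ with a central division algebra $\Delta$ over $E$.
We have found a nonzero $a \in A$ with $aAa \subset Ea$.
But if $\rho \ge 1$ is the rank of $a$ as a matrix over $\Delta$, then $\dim_E aAa = \rho^2 \dim_E \Delta$.
Hence $\Delta = E$.
\end{proof}

\subsection{Construction of small splittings}

Let $\beta \in T(Z)$ have zero image in $T(D)$.
In the sequences \eqref{e:kummer} for $N = p^e$, the transition maps between the groups $\Pic(Z)/p^e$ are surjective.
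So $\beta$ lifts to a compatible system
\[
 \alpha_e \in H^2_{\mathrm{fppf}}(Z, \mu_{p^e}).
\]
By Lemma \ref{l:basic}(ii), $\beta$ has zero image in $T(D_n)$ for every $n$.
Hence the restrictions of the $\alpha_e$ to $D_n$ define an element
\[
 \lambda_n \in \varprojlim_e \Pic(D_n)/p^e = \Pic(D_n) \otimes \ZZ_p,
\]
and $\lambda_n|_D = \lambda_1$.

Fix $h \ge 1$ and put $N = p^h$.
For each $u \in (\ZZ/N\ZZ)^\times$, we make the following choices, as in \S \ref{ss:twisted}:
\begin{itemize}
\item a $\mu_N$-gerbe $\cG_u \to Z$ with class $u\alpha_h$;
\item a twisted vector bundle $\cE_u$ of positive rank on $\cG_u$;
\item a twisted line bundle $\cN_u$ on $\cG_u|_D$, which exists because $\beta_h|_D = 0$.
\end{itemize}
Put
\[
 \cA_u = \cEnd(\cE_u), \qquad \cV_u = \cE_u|_D \otimes \cN_u^{-1}, \qquad M_u = \cN_u^{\otimes N} \in \Pic(D).
\]

\begin{lem}\label{l:small}
Let $\epsilon > 0$.
There are arbitrarily large $n$ for which one can find $u \in (\ZZ/N\ZZ)^\times$, a vector bundle $\cV$ on $D_n$, and $L \in \Pic(D)$ such that
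\[
 \cA_u|_{D_n} \cong \cEnd(\cV), \qquad \cV|_D \cong \cV_u \otimes L, \qquad |L| \le \epsilon n.
\]
\end{lem}

\begin{proof}
Let $C$ be the constant in \eqref{e:root} for $D$, and put $\eta = \epsilon/(2CN)$.
Lemma \ref{l:dirichlet} gives an arbitrarily large $e > h$, an integer $u$ prime to $p$, and $M \in \Pic(D)$ with
\[
 M \equiv u\lambda_1 \pmod{p^e} \quad \text{and} \quad |M| \le \eta\, p^e.
\]
Put $n = p^{e-h}$, so that $p^e = Nn$.

We first extend $M$ to $D_n$.
Choose $M' \in \Pic(D_n)$ with $M' \equiv u\lambda_n \pmod{p^e}$.
Then
\[
 M - M'|_D = NnQ
\]
for some $Q \in \Pic(D)$.
Since $n$ is a power of $p$, the $n$-th power map on $\cO_{D_n}$ factors through $\cO_D$.
Applying it to the transition functions of $Q$, we get $Q' \in \Pic(D_n)$ with $Q'|_D = nQ$.
Then $\tilde M = M' + NQ'$ satisfies
\[
 \tilde M|_D = M \quad \text{and} \quad \tilde M \equiv u\lambda_n \pmod N.
\]

The last congruence says that the class of $\cG_u|_{D_n}$ is the image of $\tilde M$.
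So this gerbe carries a twisted line bundle $\cN$ with $\cN^{\otimes N} \cong \tilde M$.
Put
\[
 \cV = \cE_u|_{D_n} \otimes \cN^{-1} \quad \text{and} \quad L = \cN_u \otimes \cN^{-1}|_D.
\]
These give the two required isomorphisms.
Moreover $NL = M_u - M$, so that
\[
 |L| \le C(|M| + |M_u| + 1) \le \frac{\epsilon n}{2} + C(|M_u|+1)
\]
by \eqref{e:root}.
There are only finitely many $M_u$, so $|L| \le \epsilon n$ once $e$ is large.
\end{proof}

\subsection{Completion of the proof}

Choose $\epsilon$ and $n_0$ such that Proposition \ref{p:split} applies to each of the finitely many pairs $(\cA_u, \cV_u)$.
By Lemma \ref{l:small}, its hypothesis is satisfied for some $u$, and then $\cA_u$ is generically split.
The class of $\cA_u$ is $\pm u\beta_h$ and $u$ is invertible modulo $p^h$.
Hence $\beta_h$ is trivial over the function field of $Z$.
Since $h$ was arbitrary, this proves Theorem \ref{t:key}, and with it Theorem \ref{t:main}.

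\section{\textbf{Higher dimensional case}}\label{s:higher}

The only Shimura varieties whose reductions have been considered so far are threefolds.
We end by treating the remaining cases announced in the introduction.

\subsection{Proof of Corollary \ref{c:all}}

By Theorem \ref{t:main}, we may assume that $\Omega \ne \HH_2$.
We claim that $h^{2,0}(X)=0$.
Write $\Aut(\Omega)^0 = \prod G_i$ as a product of simple groups.
By Matsushima's formula, a nonzero holomorphic $2$-form gives an irreducible representation $\bigotimes \pi_i$ in $L^2(\Gamma \backslash \Aut(\Omega)^0)$ with relative Lie algebra cohomology of type $(2,0)$.
This representation is nontrivial, and as $\Gamma$ is irreducible, each $\pi_i$ is nontrivial.
By Parthasarathy \cite{pa} and Vogan--Zuckerman \cite{vz}, a nontrivial irreducible unitary representation of $G_i$ can have cohomology of type $(q,0)$ only if
\[
 q \ge
 \begin{cases}
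  g & \text{if $G_i$ is locally isomorphic to $\Sp_{2g}(\RR)$ with $g \ge 2$;} \\
  n/2 & \text{if $G_i$ is locally isomorphic to $\SO(n,2)$ with $n \ge 5$;} \\
  n-1 & \text{if $G_i$ is locally isomorphic to $\SO^*(2n)$ with $n \ge 5$;} \\
  8 & \text{if $G_i$ is exceptional.}
 \end{cases}
\]
This list contains all Hermitian simple groups which are not of type $A$.
The degrees add up over the factors, so the total degree is at least $3$ unless $\Omega = \HH_2$.
This proves the claim.

By the Lefschetz $(1,1)$ theorem, $H^2(X,\QQ)$ is spanned by divisor classes.
By specialization, so is $H^2(X_{0,\bar k}, \QQ_\ell(1))$, and (T) follows on taking Galois invariants.

\subsection{Orthogonal fourfolds}

The group $\SO(4,2)$ has type $A_3$, and the vanishing of $h^{2,0}$ is not available for it.
Here we apply (L) twice.

\begin{thm}\label{t:four}
Let $X$ be a compact orthogonal Shimura variety of dimension $4$.
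Let $\cX$ be a smooth projective model of $X$ over $\cO_E[1/N]$, where $E \subset \CC$ is a number field and $N \ge 1$.
Then all but finitely many closed fibers of $\cX$ satisfy $(\mathrm{T})$.
\end{thm}

\begin{proof}
By Lemma \ref{l:ample}, there are finitely many compact orthogonal Shimura threefolds $X_i$ and finite morphisms $X_i \to X$, the union of whose images is the support of an effective ample divisor.
By Lemma \ref{l:split}, for each $i$ there are finitely many products of two curves $S_{ij}$ and finite morphisms $S_{ij} \to X_i$ with the same property.

We spread out these data over a finitely generated $\cO_E[1/N]$-algebra $R \subset \CC$, using $\cX_R$ as the model of $X$.
After localizing $R$, all the schemes are smooth and projective over $R$ with geometrically connected fibers, and the above properties hold in every fiber.
Let $y$ be a closed point of $\Spec R$, so that $\kappa(y)$ is finite.
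The fibers of the $S_{ij}$ at $y$ satisfy (T) by \cite{t1}.
By (L), so do the fibers of the $X_i$, and by (L) again, so does the fiber of $\cX_R$.

Finally, by Chevalley's theorem, all but finitely many closed points of $\Spec \cO_E[1/N]$ lie below a closed point of $\Spec R$.
Since (T) descends along finite extensions of the ground field, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab}
S.~Abhyankar,
\emph{On the valuations centered in a local domain},
Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem{an}
G.~W.~Anderson,
\emph{Theta functions and holomorphic differential forms on compact quotients of bounded symmetric domains},
Duke Math. J. \textbf{50} (1983), 1137--1170.

\bibitem{sga6}
P.~Berthelot, A.~Grothendieck, and L.~Illusie,
\emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch} (SGA 6),
Lecture Notes in Math. \textbf{225}, Springer-Verlag, 1971.

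\bibitem{bdj}
B.~Bhatt and A.~J.~de Jong,
\emph{Lefschetz for local Picard groups},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 833--849.

\bibitem{bo}
J.-B.~Bost,
\emph{Algebraization, transcendence, and $D$-group schemes},
Notre Dame J. Form. Log. \textbf{54} (2013), 377--434.

\bibitem{ce}
K.~\v{C}esnavi\v{c}ius,
\emph{Purity for the Brauer group},
Duke Math. J. \textbf{168} (2019), 1461--1486.

\bibitem{ch}
F.~Charles,
\emph{The Tate conjecture for K3 surfaces over finite fields},
Invent. Math. \textbf{194} (2013), 119--145.

\bibitem{cts}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov,
\emph{The Brauer--Grothendieck group},
Ergeb. Math. Grenzgeb. \textbf{71}, Springer, 2021.

\bibitem{sga2}
A.~Grothendieck,
\emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2),
North-Holland, 1968.

\bibitem{hyz}
P.~Hamacher, Z.~Yang, and X.~Zhao,
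\emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics},
\texttt{arXiv:2207.11904}.

\bibitem{hh}
H.~He and J.~W.~Hoffman,
\emph{Picard groups of Siegel modular $3$-folds and $\theta$-liftings},
J. Lie Theory \textbf{22} (2012), 769--801.

\bibitem{dj}
A.~J.~de Jong,
\emph{Smoothness, semi-stability and alterations},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem{ko}
J.~Koll\'ar,
\emph{Rational curves on algebraic varieties},
Ergeb. Math. Grenzgeb. \textbf{32}, Springer-Verlag, 1996.

\bibitem{lp}
C.~Lazda and A.~P\'al,
\emph{Cycle classes in overconvergent rigid cohomology and a semistable Lefschetz $(1,1)$ theorem},
Compos. Math. \textbf{155} (2019), 1025--1045.

\bibitem{li}
J.-S.~Li,
\emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients},
J. Reine Angew. Math. \textbf{428} (1992), 177--217.

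\bibitem{lie}
M.~Lieblich,
\emph{Twisted sheaves and the period-index problem},
Compos. Math. \textbf{144} (2008), 1--31.

\bibitem{mp}
K.~Madapusi Pera,
\emph{The Tate conjecture for K3 surfaces in odd characteristic},
Invent. Math. \textbf{201} (2015), 625--668.

\bibitem{mar}
G.~A.~Margulis,
\emph{Discrete subgroups of semisimple Lie groups},
Ergeb. Math. Grenzgeb. \textbf{17}, Springer-Verlag, 1991.

\bibitem{mau}
D.~Maulik,
\emph{Supersingular K3 surfaces for large primes},
Duke Math. J. \textbf{163} (2014), 2357--2425.

\bibitem{mi1}
J.~S.~Milne,
\emph{Values of zeta functions of varieties over finite fields},
Amer. J. Math. \textbf{108} (1986), 297--360.

\bibitem{mi2}
\bysame,
\emph{On the Hodge, Tate, and standard conjectures for abelian varieties},
\texttt{arXiv:2612.32557}.

\bibitem{mo}
M.~Morrow,
\emph{A variational Tate conjecture in crystalline cohomology},
J. Eur. Math. Soc. \textbf{21} (2019), 3467--3511.

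\bibitem{oai}
OpenAI,
\emph{The rational Hodge conjecture for CM abelian varieties},
preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{pa}
R.~Parthasarathy,
\emph{Holomorphic forms in $\Gamma \backslash G/K$ and Chern classes},
Topology \textbf{21} (1982), 157--178.

\bibitem{qi}
Y.~Qiu,
\emph{Tate classes on Siegel $3$-folds},
\texttt{arXiv:2105.03916}.

\bibitem{t1}
J.~Tate,
\emph{Endomorphisms of abelian varieties over finite fields},
Invent. Math. \textbf{2} (1966), 134--144.

\bibitem{t2}
\bysame,
\emph{Conjectures on algebraic cycles in $\ell$-adic cohomology},
Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, pp.~71--83, Amer. Math. Soc., 1994.

\bibitem{ve}
T.~N.~Venkataramana,
\emph{Cohomology of compact locally symmetric spaces},
Compos. Math. \textbf{125} (2001), 221--253.

\bibitem{vz}
D.~A.~Vogan,~Jr. and G.~J.~Zuckerman,
\emph{Unitary representations with non-zero cohomology},
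Compos. Math. \textbf{53} (1984), 51--90.

\bibitem{we}
R.~Weissauer,
\emph{Differentialformen zu Untergruppen der Siegelschen Modulgruppe zweiten Grades},
J. Reine Angew. Math. \textbf{391} (1988), 100--156.

\bibitem{xz}
L.~Xiao and X.~Zhu,
\emph{Cycles on Shimura varieties via geometric Satake},
\texttt{arXiv:1707.05700}.

\end{thebibliography}

\end{document}
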